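\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,mdframed}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}{Definition}
\newtheorem{mdresult}{Result}
\newenvironment{result}{\begin{mdframed}\begin{mdresult}}{\end{mdresult}\end{mdframed}}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\Mstar}{M^{\star}}
\newcommand{\fin}{\operatorname{in}}
\newcommand{\fout}{\operatorname{out}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\gap}{\mathrm{gap}}

\title{One-Way Matching with $k$ Players Has Ratio $2-k^{-2/3+o(1)}$,\\ and Optimal Sparsifiers for Weighted Graphs}
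\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assadi and Bernstein (SOSA 2019) showed that in unweighted graphs, a subgraph with $O_\eps(n)$ edges gives a $(3/2+\eps)$-approximate one-way protocol for maximum matching between two players, and that a subgraph with $O_\eps(n+f)$ edges keeps this ratio under $f$ edge faults. We prove the following for general graphs with arbitrary edge weights.
\begin{itemize}
\item With $k$ players and near-linear communication, the best ratio of a one-way protocol is $2-k^{-2/3+o(1)}$. We prove both the upper and the lower bound. Earlier protocols achieve $2-2^{-O(k)}$.
\item With two players, the optimal ratio $3/2$ is attained exactly, by a deterministic polynomial-time protocol that sends at most $7n$ edges.
\item A subgraph with $7n+21f/\eps$ edges preserves a $(3/2+\eps)$-approximation under $f$ edge faults. Both terms are optimal up to constant factors.
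\end{itemize}
The first result rests on an inequality for martingales whose exponent comes from a discrete stacking process. The other two come from a linear program with a constant number of constraints per vertex.
\end{abstract}

\section{Introduction}

A matching sparsifier is a small subgraph that can stand in for a graph when a large matching is computed later, after other edges have been added or some edges have failed. Assadi and Bernstein~\cite{AB19} showed that one object, the edge-degree constrained subgraph (EDCS) of Bernstein and Stein~\cite{BS15}, serves this purpose in three settings: one-way communication, stochastic matching, and fault tolerance. In each they obtained ratio $3/2+\eps$ for unweighted graphs.

For stochastic matching, ratio $1+\eps$ has since been reached~\cite{BDH20,Beh26}, and we add nothing to that problem. In the two adversarial settings $3/2$ cannot be beaten with near-linear size. What remains is to find the true size of the sparsifier, to allow weights, and to understand how the ratio degrades when a graph is sparsified many times in succession.

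Our \underline{first contribution} answers the last question: we determine the exponent of the rate at which the best $k$-player ratio tends to the greedy ratio $2$. Our \underline{second contribution} is a replacement for the EDCS that handles arbitrary weights and has optimal size, both for two players and for edge faults.

\subsection{Our Results and Techniques}

\paragraph{One-Way Communication with Many Players.}
The edges of a graph are split among $k$ players. Each sends one message to the next, and the last outputs a matching. Every single-pass streaming algorithm yields such a protocol, and the greedy algorithm gives ratio $2$ in unweighted graphs. The batch-arrival algorithm of Lee and Singla~\cite{LS17} gives $2-2^{-O(k)}$; we found no better dependence on $k$ in the literature. In the other direction, Assadi, Jiang, and Xiang~\cite{AJX1,AJX2} recently proved that the best ratio with near-linear communication tends to $2$ as $k$ grows, so that greedy is optimal for semi-streaming. We show that the convergence is polynomial and find its exponent.

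\begin{result}\label{res:many}
The best approximation ratio of a $k$-player one-way protocol for maximum matching with $n\cdot\mathrm{polylog}(n)$ words of communication is $2-k^{-2/3+o(1)}$. The upper bound holds for weighted general graphs with messages of $\mathrm{poly}(k)\cdot n$ edges. The lower bound holds for unweighted bipartite graphs.
\end{result}

The protocol is randomized and comes from the minimax theorem, so we claim no bound on its running time. We do not determine the $k^{o(1)}$ factor. The lower bound is a quantitative refinement of the random-walk construction of~\cite{AJX2}.

\paragraph{One-Way Communication with Two Players.}
Goel, Kapralov, and Khanna~\cite{GKK12} obtained ratio $3/2$ with $O(n)$ edges in unweighted bipartite graphs, and showed that any smaller constant needs $n^{1+\Omega(1/\log\log n)}$ bits. For unweighted general graphs,~\cite{LS17} gives $5/3$, and Theorem~1 of~\cite{AB19} gives $3/2+\eps$ with $O(n\eps^{-2}\log(1/\eps))$ edges. Weights have been handled by reductions to the unweighted case, for bipartite graphs in~\cite{BDL21} and for general graphs with random order or random partition in~\cite{HW24}. These also lose an $\eps$, and their size grows as $\eps\to0$.

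\begin{result}\label{res:two}
In general graphs with arbitrary weights, there is a deterministic polynomial-time two-player one-way protocol with ratio exactly $3/2$ that sends at most $7n$ edges.
\end{result}

\paragraph{Fault-Tolerant Matching.}
Here a subgraph must approximate the maximum matching after any $f$ edges are deleted from both it and the graph. Theorem~3 of~\cite{AB19} gives ratio $3/2+\eps$ in unweighted graphs with $O(\eps^{-2}(n\log(1/\eps)+f))$ edges.

\begin{result}\label{res:fault}
Every weighted graph has a $(3/2+\eps)$-approximate $f$-tolerant subgraph with $O(n+f/\eps)$ edges. Neither term can be improved in general.
\end{result}

\subsection*{Overall Proof Strategy}

For Result~\ref{res:many} we fix an input distribution, as in~\cite{AB21,DGR25}. Each player sends several samples from the conditional law of its part of the optimum, much like the stochastic matching algorithm of~\cite{BFHR19}. Think of an unweighted bipartite graph, and let $T$ be a minimum vertex cover of the edges that the last player sees. As the messages are revealed, the probability that a vertex lies in $T$ is a martingale. Once an edge is sent, the martingales of its endpoints sum to at least $1$ forever.

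We round these martingales to fractional covers of the optimal edges that were not sent. Rounding at the threshold $1/2$ gives ratio $2$. We instead round along a ramp of width $\delta$, which costs about $\delta^2$. We gain about $\delta s$ if the ramp is always a little steeper on an $s$-fraction of its width around the current value. Such a steep spot can be made to follow a moving point for about $s^{-3}$ steps, so we can take $\delta\approx s\approx k^{-1/3}$. The cubic law is the one behind the maximum overhang of a stack of blocks~\cite{PPTWZ09}, which suggested our energy argument. Weights are handled by slicing the dual solution into levels, a form of the unfolding of~\cite{KLST01,BDL21}.

For Results~\ref{res:two} and~\ref{res:fault}, each vertex reserves fractional replacement edges in advance. If its optimal edge is discarded, it uses them instead. The reservations solve a linear program, and a basic solution is sparse.

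\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:round} proves the rounding lemma and Section~\ref{sec:many} proves Result~\ref{res:many}. Sections~\ref{sec:two} and~\ref{sec:fault} prove Results~\ref{res:two} and~\ref{res:fault}; they can be read directly after Section~\ref{sec:prelim}. The appendix has the size lower bound for Result~\ref{res:fault}.

\section{Preliminaries and Notation}\label{sec:prelim}

\paragraph{Notation.}
We write $[t]=\{1,\dots,t\}$ and $x_+=\max(x,0)$. Input graphs are simple, have $n$ vertices, and have positive integer weights $w_e$. The maximum weight of a matching in $G$ is $\mu(G)$. An edge is always given, and sent, together with its weight.

In the $k$-player model, player $t$ holds a part $E_t$ of a partition of $E(G)$. The players know the vertex set and an arbitrary upper bound on the weights, and may use public coins. The output must always be a matching of $G$. A protocol has \emph{ratio} $\alpha$ if the expected weight of its output is at least $\mu(G)/\alpha$ on every input.

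\begin{proposition}[Edmonds~\cite{Edm65}]\label{prop:edmonds}
Let $G$ be a weighted graph, possibly with parallel edges, and let $U$ range over vertex sets of odd size at least $3$.
\begin{enumerate}[(i)]
\item If $\xi\in\mathbb{R}_{\ge0}^{E}$ has total at most $1$ at each vertex and at most $(|U|-1)/2$ inside each $U$, then $\sum_e w_e\xi_e\le\mu(G)$.
\item There are $y_v,z_U\ge0$ with $\sum_v y_v+\sum_U z_U(|U|-1)/2=\mu(G)$ such that every edge $e=uv$ has $y_u+y_v+z(e)\ge w_e$, where $z(e):=\sum_{U\ni u,v}z_U$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Doob's inequality]\label{prop:doob}
A nonnegative martingale $(Z_t)$ of mean $\sigma$ satisfies $\Pr(\max_t Z_t\ge\lambda)\le\sigma/\lambda$. Integrating over $\lambda$ gives $\Ex\min(1,\max_t Z_t)\le\zeta+\sigma\ln(1/\zeta)$ for every $\zeta\in(0,1)$.
\end{proposition}

\section{A Rounding Lemma for Martingales}\label{sec:round}

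In the following lemma, think of $Y$ as the indicator that a vertex is in the final cover, and of $\phi_t$ as the fractional value that the vertex receives at time $t$.

\begin{lemma}\label{lem:round}
For every $c>0$ and every sufficiently large $P$, there is $\gamma\in[P^{-1/3-c},P^{-1/3}]$ such that the following holds with $\zeta:=\gamma^3$. Let $\cF_1\subseteq\dots\subseteq\cF_{P+1}$ be a filtration of a finite probability space, where $\cF_{P+1}$ contains all events. To every $\{0,1\}$-valued variable $Y$, every $t\in[P]$, and every $\sigma$-field $\cG\subseteq\cF_{t+1}$, one can assign a $\cG$-measurable variable $\phi_t(Y\mid\cG)\in[0,1]$, defined without reference to $\cF_1,\dots,\cF_t$, so that:
\begin{enumerate}[(a)]
\item For all $Y,\tilde Y$: \ $\phi_t(Y\mid\cG)+\phi_t(\tilde Y\mid\cG)\ge1-\zeta-\frac{64}{\gamma}\Pr(Y=\tilde Y=0\mid\cG)$.
\item For every chain $\cG_0\subseteq\dots\subseteq\cG_r\subseteq\cF_{t+1}$: \ $\sum_{j<r}\Ex\big(\phi_t(Y\mid\cG_{j+1})-\phi_t(Y\mid\cG_j)\big)^2\le\zeta^{-1}\,\Ex Y$.
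\item $\Ex\big[(1-Y)\max_{t\in[P]}\phi_t(Y\mid\cF_t)\big]\le(1-\gamma^2/64)\,\Ex Y$.
\end{enumerate}
\end{lemma}

The proof uses a deterministic fact about a function that grows in response to a sequence of real \emph{requests}. At each request, the function is either already strongly concave there or is raised there.

\begin{lemma}\label{lem:profile}
Fix an integer $J\ge1$ and put $K:=100J$. Let $m$ be a sufficiently large integer and $s:=m^{-J}/8$. To every real sequence $\ba$ of length at most $(m^3/\ln^2m)^J$ one can assign a continuously differentiable, piecewise quadratic function $R[\ba]$ on $\mathbb{R}$ so that:
\begin{enumerate}[(R1)]
\item $R[\ba]$ vanishes outside $[-3/4,3/4]$ and $-K\le R[\ba]''\le1$. If no term of $\ba$ is in $(-1,1)$, then $R[\ba]\equiv0$.
\item Let $D:=R[\ba,b]-R[\ba]$ be the change caused by appending a request $b$. Then $D\ge0$. If $|b|\le1/5$, then for all $y\in[b,b+s]$,
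\[R[\ba]'(b+s)-R[\ba]'(b)\le-14s+17D(y)/s.\]
\item $R[-\ba](y)=R[\ba](-y)$. For sequences of equal length, $\|R[\ba]'-R[\tilde\ba]'\|_\infty\le m^6\min(1,\|\ba-\tilde\ba\|_\infty)$.
\end{enumerate}
\end{lemma}

We first deduce Lemma~\ref{lem:round} and then construct the functions.

\subsection*{Proof of Lemma~\ref{lem:round} (assuming Lemma~\ref{lem:profile})}

Fix $J$ with $7/(3J)<c$, and take the least $m\ge2$ with $(m^3/\ln^2m)^J\ge P$. Then $m=P^{1/(3J)+o(1)}$. Put
\[\eta:=m^{-7},\qquad\gamma:=\eta s,\qquad\delta:=\gamma/16,\qquad X:=(2Y-1)/\delta.\]
For large $P$, $\gamma$ is in the stated range.

We define variables $a_P,\dots,a_1$ backwards in time. Given $a_P,\dots,a_{t+1}$, let $R_{t+1}:=R[a_P,\dots,a_{t+1}]$. This is a random function, and $R_{P+1}\equiv0$. For $\cG\subseteq\cF_{t+1}$ let
\[\Psi(a):=a+\eta\,\Ex[R_{t+1}'(a)\mid\cG].\]
By (R1), $\Psi$ is continuous, has slope at least $1/2$, and is the identity outside $[-3/4,3/4]$. Let $a_t(\cG)$ be the solution of $\Psi(a)=\Ex[X\mid\cG]$. Set
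\[a_t:=a_t(\cF_t),\qquad\phi_t(Y\mid\cG):=\tfrac12\big(1+\clip a_t(\cG)\big),\]
where $\clip$ is the projection onto $[-1,1]$. Finally put $R_1:=R[a_P,\dots,a_1]$.

Let $\cE$ be the event that some $a_t$ exceeds $-1$. Since $a_t>-1$ implies $\Ex[Y\mid\cF_t]>(1-\delta)/2$, Doob's inequality gives
\begin{equation}\label{eq:active}
\Pr(\cE)\le2\,\Ex Y/(1-\delta).
\end{equation}

\paragraph{Property (a).}
Tildes denote the objects defined from $\tilde Y$. Let $\sigma(\cG):=\Ex[\,|X+\tilde X|\mid\cG]$. Writing $a=a_t(\cG)$ and $\tilde a=\tilde a_t(\cG)$, we show by downward induction on $t$ that
\begin{equation}\label{eq:mirror}
\big|\Psi(a)-\Psi(-\tilde a)-\Ex[X+\tilde X\mid\cG]\big|\le\sigma(\cG)+\zeta/2.
\end{equation}
Since $\Psi$ has slope at least $1/2$, this implies $|a+\tilde a|\le4\sigma(\cG)+\zeta$.

The left side of~\eqref{eq:mirror} equals $\eta\,|\Ex[R_{t+1}'(-\tilde a)+\tilde R_{t+1}'(\tilde a)\mid\cG]|$, which is zero for $t=P$. For $t<P$, apply (R3) to the sequences $(a_i)_{i>t}$ and $(-\tilde a_i)_{i>t}$. Then use the induction hypothesis, and Proposition~\ref{prop:doob} for the martingale $(\sigma(\cF_i))_{i>t}$ conditioned on $\cG$. The left side is at most
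\[\frac1m\,\Ex\Big[\min\big(1,\max_{i>t}|a_i+\tilde a_i|\big)\ \Big|\ \cG\Big]\le\frac{5\zeta+4\sigma(\cG)\ln(1/\zeta)}{m}.\]
As $\ln(1/\zeta)=O_J(\ln m)$, this proves~\eqref{eq:mirror}.

Let $\pi:=\Pr(Y=\tilde Y=0\mid\cG)$. Then $\Ex[X+\tilde X\mid\cG]=\sigma(\cG)-4\pi/\delta$. So~\eqref{eq:mirror} gives $\Psi(a)-\Psi(-\tilde a)\ge-4\pi/\delta-\zeta/2$, and hence $a+\tilde a\ge-8\pi/\delta-\zeta$. Property (a) follows because $\clip a+\clip\tilde a\ge\min(0,a+\tilde a)$.

\paragraph{Property (b).}
Let $X_j:=\Ex[X\mid\cG_j]$ and $Q_j:=\Ex[R_{t+1}\mid\cG_j]$. The slope bound and Cauchy--Schwarz on $[-1,1]$ give
\[\big(a_t(\cG_{j+1})-a_t(\cG_j)\big)^2\le8(X_{j+1}-X_j)^2+8\eta^2\|Q_{j+1}'-Q_j'\|_\infty^2\le8(X_{j+1}-X_j)^2+16\eta^2\!\int(Q_{j+1}''-Q_j'')^2.\]
Martingale increments are orthogonal, and $R_{t+1}\equiv0$ outside $\cE$. So the expectations sum to at most $8\operatorname{Var}X+32\eta^2K^2\Pr(\cE)$. By~\eqref{eq:active} this is $O(\gamma^{-2})\,\Ex Y$, which is at most $\zeta^{-1}\Ex Y$.

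\paragraph{Property (c).}
Let $A_0:=-1$, $A_t:=\max(A_{t-1},\clip a_t)$, and $\Delta_t:=A_t-A_{t-1}$. The maximum in (c) is $\Phi:=(1+A_P)/2$. Let $g(a):=-1+15(1-5|a|)_+$. Then $g\le14$, $g=-1$ outside $[-1/5,1/5]$, and $\int_{-1}^1g=1$. Define the potential
\[\Gamma_t(a):=\frac{a^2}{2}+\eta R_t(a+s)+\gamma\int_{-1}^ag.\]
It satisfies $\Gamma_t''\ge1-\eta K-75\gamma\ge1/2$.

\begin{claim}\label{clm:step}
For every outcome and every $t\in[P]$, \ $\Gamma_{t+1}(A_t)-\Gamma_t(A_{t-1})\le\Delta_t\big(A_t+\eta R_{t+1}'(A_t)\big)$.
\end{claim}
\begin{proof}
Let $D:=R_t-R_{t+1}\ge0$. The case $\Delta_t=0$ is immediate. Otherwise $b:=A_t=\min(a_t,1)$. Since $\Gamma_{t+1}''\ge1/2$, the left side minus the right side is at most
\[\eta\Delta_tZ-\Delta_t^2/4-\eta D(A_{t-1}+s),\qquad\text{where }Z:=R_{t+1}'(b+s)-R_{t+1}'(b)+s\,g(b).\]
If $|b|>1/5$, then $Z\le0$ by (R1). Otherwise $b=a_t$ and $Z\le15s$, which settles the case $\Delta_t\ge60\eta s$. If $\Delta_t<60\eta s$, then $A_{t-1}+s\in[b,b+s]$, so (R2) gives $Z\le17D(A_{t-1}+s)/s$. Hence $\Delta_tZ\le1020\,\eta D(A_{t-1}+s)\le D(A_{t-1}+s)$.
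\end{proof}

Given $\cF_t$, the right side of Claim~\ref{clm:step} has expectation $\Delta_t\Psi(A_t)$, with $\Psi$ taken for $\cG=\cF_t$. This is at most $\Delta_t\Ex[X\mid\cF_t]$, because $A_t\le a_t$ whenever $\Delta_t>0$. Sum over $t$, and use $\sum_t\Delta_t=2\Phi$ and $\Gamma_1(-1)=1/2$:
\[\Ex[2\Phi X]\ge\Ex\Big[-2\Phi(1-\Phi)+\gamma\int_{-1}^{2\Phi-1}g\Big].\]
The function $\Phi\mapsto\int_{-1}^{2\Phi-1}g-\Phi$ is $27$-Lipschitz and vanishes at $0$ and $1$, so it is at least $-54\Phi(1-\Phi)$. Also $54\gamma\le2$ and $\Phi(1-\Phi)\le\mathbf 1_{\cE}-\Phi$. Therefore
\[\Ex[2\Phi X]\ge(4+\gamma)\Ex\Phi-4\Pr(\cE).\]
Multiply by $\delta/2$ and put $\lambda:=2\delta+\gamma\delta/2$. By~\eqref{eq:active},
\[(1+\lambda)\,\Ex[(1-Y)\Phi]\le(1-\lambda)\Ex[Y\Phi]+2\delta\Pr(\cE)\le(1-\lambda+4\delta+8\delta^2)\,\Ex Y=\Big(1+\lambda-\frac{\gamma^2}{32}\Big)\Ex Y.\]
Since $\lambda\le1$, this proves (c). \qed

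\subsection*{Proof of Lemma~\ref{lem:profile}}

We define a random function $S$ and let $R[\ba]:=\Ex S/(6J)$. It is built from piles of bumps at $J$ scales. One pile can absorb almost $m^3$ requests. Piles are cleared at random times, and a bump at the next larger scale makes up for each clearing. Asymptotic notation refers to $m\to\infty$ with $J$ fixed.

\paragraph{Cells and bumps.}
For $0\le j\le J$, divide $\mathbb{R}$ into closed \emph{level-$j$ cells} of length $d_j:=m^{-j}/2$, with $1/4$ as an endpoint. The cells inside $[-1/4,1/4]$ are the \emph{nodes} of an $m$-ary tree. Its root is $[-1/4,1/4]$ and its leaves have length $4s$.

For a level-$j$ cell $i$ with center $p_i$, let $B_i\ge0$ be the continuously differentiable function with $B_i''=-2$ on $i$, with $B_i''=1$ on the two adjacent cells, and with $B_i=0$ elsewhere. Then $B_i\ge d_j^2/8$ within distance $d_j$ of $p_i$, and the level-$j$ bumps sum to the constant $d_j^2$.

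\paragraph{Piles.}
Each internal node $q$, say of level $j-1$, has a \emph{log}, which is a sequence of children of $q$. The log determines a \emph{pile} $F_q=\sum_ih_iB_i$, where $i$ ranges over all level-$j$ cells. Start from $F_q=0$, and for each entry $i$ of the log do two things:
\begin{enumerate}
\item If $F_q''>-K$ on $i$, add $B_i$ to $F_q$.
\item While $F_q''\ge3$ on some level-$j$ cell $i'$, add $B_{i'}$ to $F_q$.
\end{enumerate}
Note that on cell $i$, $F_q''$ is the integer $h_{i-1}-2h_i+h_{i+1}$. A child $i$ is \emph{full} if $F_q''\le-K$ on $i$. The node $q$ is \emph{jammed} if its log has more than $m^3/\ln m$ entries.

\begin{claim}\label{clm:pile}
The procedure terminates with $-K-1\le F_q''\le2$. A child can become full only when it is itself appended to the log. If $q$ is not jammed, then $F_q=o(d_{j-1}^2)$ uniformly, and $F_q$ is supported within distance $o(d_{j-1})$ of $q$.
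\end{claim}
\begin{proof}
Adding $B_i$ changes the energy $\sum_i(h_{i+1}-h_i)^2$ by $2-2F_q''|_i$. This is at most $2K$ in step~1 and at most $-4$ in step~2. So a log of length $\ell$ adds at most $\ell+K\ell/2\le K\ell$ bumps. Adding $B_i$ lowers $F_q''$ only on $i$, by $2$, and in step~2 it leaves $F_q''\ge1$ there. This gives the first two statements.

Let $h^*:=\max_ih_i$. At a distance of $\ell'$ cells from a maximizer, the height is at least $h^*-(K+1)\ell'^2$. If $q$ is not jammed, then $(h^*)^{3/2}=O(\sum_ih_i)=o(m^3)$. So $h^*=o(m^2)$ and $F_q\le h^*d_j^2=o(d_{j-1}^2)$.

A cell outside $q$ with positive height received its bumps in step~2, so $F_q''\ge1$ on it. Moving towards $q$ from the outermost such cell, the heights therefore rise by at least $1,2,3,\dots$. That cell is thus within $\sqrt{2h^*}=o(m)$ cells of $q$.
\end{proof}

\paragraph{The function $S$.}
Put $S_q:=0$ for a leaf, $S_q:=B_q$ for a jammed node, and otherwise
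\[S_q:=F_q+\sum_{i\text{ a child of }q,\ i\text{ not full}}S_i.\]
By induction, $0\le S_q\le B_q$. Indeed, the displayed function is $o(d_{j-1}^2)$ and is supported within distance $d_{j-1}$ of $p_q$, where $B_q\ge d_{j-1}^2/8$.

Let $S:=S_{\mathrm{root}}$. Unrolling the definition gives $S=\sum_qT_q$ over internal nodes, where $T_q\in\{0,F_q,B_q\}$ is determined by the logs of $q$ and its ancestors. Each $T_q$ is supported in the support of $B_q$, so at most $3J$ terms matter at any point. Hence $-3J(K+1)\le S''\le6J$.

\paragraph{Processing requests.}
Let $\rho:=\ln^2m/m^3$. Choose $\theta_1,\dots,\theta_J$ independently and uniformly from $[2,3]$. One fair coin decides whether all choices of order among cells, here and in step~2, are made from the left or from the right. Each request gets an independent \emph{rank} in $[J]$ with $\Pr(\text{rank}\le j)=\rho^{J-j}$.

All logs start empty. To process a request $b$, go through $j=J,J-1,\dots$ down to its rank, and \emph{touch} every level-$j$ node $i$ with $|b-p_i|\le\theta_jd_j$. Touching $i$ erases the log of $i$, if it has one, and appends $i$ to the log of its parent. A request touches at most $7$ nodes per level.

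Property (R1) and the symmetry in (R3) are now immediate. For the remaining properties we need that each log depends on few requests.

\begin{claim}\label{clm:memory}
Fix $\ba$ and an internal node $q$ of level $j-1$. There is a set $Z_q$ of indices, determined by $\ba$ and the ranks, with $\Ex|Z_q|\le1/\rho$ and the following property. If any $\tilde\ba$ with $\|\ba-\tilde\ba\|_\infty\le d_j$ is processed with the same ranks, then every entry of the final log of $q$ comes from an index in $Z_q$.
\end{claim}
\begin{proof}
For the root, take all indices of rank $1$. Their expected number is at most $\rho^{-J}\rho^{J-1}$. For $j\ge2$, call an index \emph{relevant} if its rank is at most $j$ and its request in $\ba$ is within $d_{j-1}$ of $p_q$. Under $\tilde\ba$, only relevant indices touch children of $q$, since $d_{j-1}/2+4d_j\le d_{j-1}$. Moreover, every relevant index of rank at most $j-1$ touches $q$. Let $Z_q$ be the relevant indices after the last such one, or all of them if there is none. Given the set of relevant indices, each has rank at most $j-1$ independently with probability $\rho$. So $\Ex|Z_q|\le1/\rho$.
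\end{proof}

\paragraph{Property (R2).}
We first show that touching a node $i$ with parent $q$ never decreases $S_q$, and hence never decreases $S$. If $q$ is jammed afterwards, then $S_q$ has its largest possible value $B_q$. Otherwise $F_q$ does not decrease and no child other than $i$ becomes full. The only term that can be lost is $S_i$, and only if $i$ was not full. In that case $F_q$ gains at least $B_i\ge S_i$. Thus $D\ge0$.

Now let $|b|\le1/5$ and $I:=[b,b+s]$. Write $S$ and $S^+$ for the function before and after $b$ is processed. At most $2J$ internal nodes meet $I$. By Claim~\ref{clm:memory} and Markov's inequality, with probability $1-o(1)$ each of them has $7(|Z_q|+1)\le m^3/\ln m$. Then none of them is jammed before $b$ or during its level-$J$ touches. On this event there are two cases.
\begin{itemize}
\item Every leaf meeting $I$ is full or has a full ancestor. For a point of $I$, the highest full node containing it has a parent $q$ with $T_q=F_q$. So $S''\le6J-K$ on $I$.
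\item Some leaf $i$ meeting $I$ is not full and has no full ancestor. This is still so when $b$ touches $i$. So $S^+-S\ge B_i\ge2s^2$ on $I$.
\end{itemize}
In both cases, for every $y\in I$,
\[S'(b+s)-S'(b)\le(6J-K)s+(K/s)(S^+-S)(y).\]
On the complementary event the left side is at most $6Js$. Taking expectations and dividing by $6J$ gives (R2), since $K/(6J)=50/3$.

\paragraph{Property (R3).}
Process $\ba$ and $\tilde\ba$ with the same randomness, and let $\sigma:=\|\ba-\tilde\ba\|_\infty$. Let $q$ have level $j-1$, and suppose $\sigma\le d_j$. Given the ranks and the coin, the final log of $q$ in either run is determined by the following comparisons, for each index in $Z_q$:
\begin{itemize}
\item for each child $i$, whether the distance from this request to $p_i$ is at most $\theta_jd_j$;
\item if $q$ is not the root, whether the least distance to $p_q$, over the requests of rank at most $j-1$ from this index on, is at most $\theta_{j-1}d_{j-1}$.
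\end{itemize}
The compared distances differ by at most $\sigma$ between the runs and do not depend on the $\theta$'s. So each comparison differs with probability at most $\sigma/d_j$. The logs of $q$ therefore differ with probability at most $(m+1)\sigma/(\rho d_j)\le m^4\sigma/d_j$. This bound is trivial if $\sigma>d_j$.

Including the ancestors of $q$, the term $T_q$ differs with probability at most $Jm^4\sigma/d_j$. Also $|T_q'|\le3(K+1)d_{j-1}=O(md_j)$. Summing over the at most $3J$ terms at a point gives $\|R[\ba]'-R[\tilde\ba]'\|_\infty=O(m^5)\sigma$. By (R1) the same quantity is $O(1)$. This proves (R3). \qed

\section{One-Way Communication with Many Players}\label{sec:many}

\subsection*{The Protocol}

\begin{theorem}[Formalizing the upper bound in Result~\ref{res:many}]\label{thm:upper}
For every $c>0$ and every sufficiently large $k$, there is a $k$-player one-way protocol for maximum weight matching in general graphs with ratio $2-k^{-2/3-c}$, in which every message is a list of matchings with at most $k^6n$ edges in total.
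\end{theorem}

Let $P:=k-1$. Take $\gamma$ and $\zeta$ from Lemma~\ref{lem:round}, applied with $\min(c/3,1/10)$ in place of $c$. Put $r:=\lceil2P/\zeta^3\rceil$ and $\alpha:=2-\gamma^2/100$. For large $k$ we have $Prn/2\le k^6n$ and $\alpha\le2-k^{-2/3-c}$.

Fix a distribution on inputs. Let $\Mstar$ be a maximum weight matching, chosen as a function of the input, and let $\Mstar_t:=\Mstar\cap E_t$.

\begin{mdframed}
\underline{A $k$-player protocol for a known input distribution.}
\begin{enumerate}
\item Player $t\le P$ draws independent samples $M_{t,1},\dots,M_{t,r}$ from the conditional law of $\Mstar_t$ given $E_t$ and the message received. It appends them to that message and passes it on.
\item Player $k$ outputs a maximum weight matching of the graph $H$ formed by $E_k$ and all the samples.
\end{enumerate}
\end{mdframed}

\begin{lemma}\label{lem:bayes}
For every input distribution, $\Ex\mu(G)\le\alpha\,\Ex\mu(H)$.
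\end{lemma}

This implies Theorem~\ref{thm:upper}. There are finitely many inputs, and finitely many deterministic protocols in which each player appends $r$ matchings of its own edges. By the lemma, against every input distribution some such protocol makes $\Ex[\alpha\mu(H)-\mu(G)]$ nonnegative. By the minimax theorem, some distribution over these protocols does so for every input.

\begin{proof}[Proof of Lemma~\ref{lem:bayes}]
Take a dual solution $(y,z)$ for $H$ from Proposition~\ref{prop:edmonds}, chosen as a function of $H$. For every $U$ with $|U|>1/\zeta$, add $z_U/2$ to $y_v$ for all $v\in U$ and set $z_U$ to zero. The solution stays feasible for $H$, and its value satisfies
\[\val:=\sum_vy_v+\sum_Uz_U\frac{|U|-1}{2}\le\frac{\mu(H)}{1-\zeta}.\]
For $\theta\ge0$ let $Y_{v,\theta}$ be the indicator of $y_v>\theta$, so that $y_v=\int_0^\infty Y_{v,\theta}\,d\theta$.

Let $\cG_{t,j}$ be generated by the samples of players $1,\dots,t-1$ and by $M_{t,1},\dots,M_{t,j}$. We apply Lemma~\ref{lem:round} to $\cF_t:=\cG_{t,j_t}$, where the indices $j_t\in\{0,\dots,r-1\}$ are chosen in the order $t=P,\dots,1$. Once $j_P,\dots,j_{t+1}$ are fixed, $\phi_t(\,\cdot\mid\cG_{t,j})$ is defined for all $0\le j\le r$. For a vertex $v$ and an edge $e=uv$ put
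\begin{align*}
b_{t,j}(v)&:=\int_0^\infty\phi_t(Y_{v,\theta}\mid\cG_{t,j})\,d\theta,\\
\gap_{t,j}(e)&:=\big((1-3\zeta)w_e-b_{t,j}(u)-b_{t,j}(v)\big)_+,\\
\err_{t,j}&:=\Ex\sum_{e\in\Mstar_t\setminus(M_{t,1}\cup\dots\cup M_{t,j})}\gap_{t,j}(e).
\end{align*}
The integral is finite, since (c) forces $\phi_t=0$ when $Y\equiv0$.

\begin{claim}\label{clm:err}
$\sum_{j<r}\err_{t,j}\le2\zeta^{-2}\,\Ex\val$.
\end{claim}

Assume the claim for now. Choose $j_t$ with $\err_{t,j_t}\le(\zeta/P)\,\Ex\val$, and let
\[\beta_v:=\int_0^\infty(1-Y_{v,\theta})\max_t\phi_t(Y_{v,\theta}\mid\cF_t)\,d\theta.\]
Then $b_{t,j_t}(v)\le y_v+\beta_v$ for all $t$, and (c) gives $\Ex\beta_v\le(1-\gamma^2/64)\,\Ex y_v$.

An edge $e=uv$ of $\Mstar$ that lies in $H$ has $w_e\le y_u+y_v+z(e)$. Any other edge of $\Mstar$ lies in some $\Mstar_t$ with $t\le P$ and in no sample, and it has
\[(1-3\zeta)w_e\le y_u+y_v+\beta_u+\beta_v+\gap_{t,j_t}(e).\]
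Summing over the matching $\Mstar$ gives
\[(1-3\zeta)\,\Ex\mu(G)\le\Ex\val+\sum_v\Ex\beta_v+\sum_t\err_{t,j_t}\le\Big(2-\frac{\gamma^2}{64}+\zeta\Big)\frac{\Ex\mu(H)}{1-\zeta}.\]
As $\zeta=\gamma^3$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:err}]
Given $E_t$ and the message received by player $t$, the matchings $\Mstar_t,M_{t,1},\dots,M_{t,r}$ are independent and identically distributed. The function $\gap_{t,j}$ is $\cG_{t,j}$-measurable. Hence
\[\err_{t,j}=\Ex\sum_{e\in N_j}\gap_{t,j}(e),\qquad\text{where }N_j:=M_{t,j+1}\setminus(M_{t,1}\cup\dots\cup M_{t,j}).\]
The matching $N_j$ is $\cG_{t,j+1}$-measurable and lies in $H$. So for $e=uv\in N_j$, the set of $\theta\in[0,w_e]$ with $Y_{u,\theta}=Y_{v,w_e-\theta}=0$ has measure $(w_e-y_u-y_v)_+\le z(e)$. Let
\[V_j(v):=\int_0^\infty\big(\phi_t(Y_{v,\theta}\mid\cG_{t,j+1})-\phi_t(Y_{v,\theta}\mid\cG_{t,j})\big)^2d\theta.\]
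Apply (a) to $Y_{u,\theta}$ and $Y_{v,w_e-\theta}$ with $\cG=\cG_{t,j+1}$. Pass to $\cG_{t,j}$ using $|x|\le\zeta+x^2/\zeta$ at each endpoint, and integrate over $\theta\in[0,w_e]$. This gives
\[\gap_{t,j}(e)\le\frac{64}{\gamma}\,\Ex[z(e)\mid\cG_{t,j+1}]+\frac{V_j(u)+V_j(v)}{\zeta}.\]
The sets $N_j$ are disjoint, so $\sum_j\sum_{e\in N_j}z(e)\le\sum_Uz_U\binom{|U|}{2}\le\val/\zeta$. Each $N_j$ is a matching, and (b) gives $\sum_j\sum_v\Ex V_j(v)\le\Ex\val/\zeta$. The total is at most $(64/\gamma+1/\zeta)\,\Ex\val/\zeta\le2\zeta^{-2}\Ex\val$.
\end{proof}

\subsection*{Optimality of the Exponent}

\begin{theorem}[Formalizing the lower bound in Result~\ref{res:many}]\label{thm:lower}
For every $k\ge2$ there is $c_k>0$ such that, for all large $n$, every $k$-player one-way protocol with messages of $n^{1+c_k/\log\log n}$ bits has ratio at least $2-O\big((\log k/k)^{2/3}\big)$, even on unweighted bipartite graphs.
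\end{theorem}

The plan is that of Assadi, Jiang, and Xiang~\cite{AJX2}: label the vertices by delayed random walks, and match walks whose maxima are mirror images reached at the same time. The new ingredients are unevenly spaced states and a geometric delay, which give the sharp rate. Our instance has vertices that are neither matched nor in the cover, so we give the embedding into a graph in full. It uses the nearly orthogonal vectors of~\cite{FLNRRS02,GKK12} and plays the role of the blueprint theorem of~\cite{AJX1}.

\paragraph{The walk.}
Fix a rational $\eps\in(0,1/100]$. Let $z_0:=0$ and $z_{i+1}:=z_i+\eps+z_i^2$, and let $L$ be the last index with $z_L\le1/2$. Then $z_L\ge1/4$. The sequence passes $\sqrt\eps$ in $O(\eps^{-1/2})$ steps and goes from $z$ to $2z$ in $O(1/z)$ steps, so $L=O(\eps^{-1/2})$.

Put $c_{\pm i}:=\frac12\pm\frac{z_i}{2z_L}$ and $g_i:=c_{i+1}-c_i$. Then $c_{-L}=0$, $c_L=1$, $c_1\le\frac12+2\eps$, $g_i\ge\eps$, and $g_{-i}=g_{i-1}$. For $1\le i<L$,
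\begin{equation}\label{eq:gaps}
\frac{g_i}{g_{-i}}=1+z_i+z_{i-1}\le2c_i\le\frac{c_{i+1}}{c_{-i+1}}.
\end{equation}
The walk lives on $\{-L,\dots,L\}$ and is absorbed at $\pm L$. From an interior state $i$ it moves up with probability $p_i:=g_{i-1}/(g_{i-1}+g_i)$, and down otherwise. Thus $p_{-i}=1-p_i$, and the $c$-value of the state is a martingale. Let $\beta:=\eps/(4L)$. The walk starts in state $-L+1$ at a random time, which equals $t\ge1$ with probability $\beta(1-\beta)^{t-1}$.

Put $\kappa:=c_{-L+1}\ge\eps$ and $P:=2\lceil\beta^{-1}\ln(2/\eps^2)\rceil=O(\eps^{-3/2}\log(1/\eps))$. A walk is \emph{ruined} if it is at $-L$ at time $P$. It has \emph{type} $(i,t)$ if it is ruined and its maximum is $i$, first reached at time $t$. Let $q(i,t)$ be the probability of this type.

\begin{claim}\label{clm:walk}
The probability of not being ruined lies in $[\kappa,(1+\eps)\kappa]$, and
\[\sum_{1\le i<L}\ \sum_t\min\big(q(i,t),q(-i,t)\big)\ge(1-9\eps)\kappa.\]
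\end{claim}
\begin{proof}
Define $\psi_{-L}:=0$ and $\psi_{i+1}:=\psi_i+g_i(L-i)/(2L)$. Then $\psi$ is increasing and at most $1$. One step from an interior state $i$ lowers it in expectation by $\frac{g_{i-1}g_i}{2L(g_{i-1}+g_i)}\ge\beta\ge\beta\psi_i$. So $(1-\beta)^{-\ell}$ times the $\psi$-value after $\ell$ steps is a supermartingale until absorption. This has two consequences. First, the walk survives $\ell$ steps after its start with probability at most $(1-\beta)^\ell$. Hence it is unabsorbed at time $P$ with probability at most $2(1-\beta)^{P/2}\le\eps^2\le\eps\kappa$. Since it ends at $L$ with probability $\kappa$, the first statement follows. Second, for $1\le i<L$, the passage time $\tau$ from $-i$ to $i$ satisfies
\[\Ex\big[(1-\beta)^{-\tau}\,\mathbf 1_{\tau<\infty}\big]\le\psi_{-i}/\psi_i\le1.\]

Let $f_i(t)$ be the probability that the first visit to $i$ is at time $t$. The inequality $f_i(t-\ell)\le(1-\beta)^{-\ell}f_i(t)$, for $\ell\ge0$, holds for $i=-L+1$. It is preserved by convolution, so it holds for all interior $i$. Therefore, for $1\le i<L$,
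\[f_i(t)=\sum_\ell f_{-i}(t-\ell)\Pr(\tau=\ell)\le f_{-i}(t).\]
Without the deadline $P$, type $(i,t)$ would have probability $f_i(t)g_i/c_{i+1}$. By~\eqref{eq:gaps}, for $i\ge1$ this is at most the corresponding probability for $(-i,t)$. These probabilities sum, over $i\ge1$ and $t$, to $\kappa(1-c_1)/c_1\ge(1-8\eps)\kappa$. The deadline removes total probability at most $\eps\kappa$.
\end{proof}

\paragraph{Labels.}
Let $C$ be a common denominator of the $p_i$ and of the probabilities of the start times in $[P]$, and let $Q:=C^P$. A \emph{label} $\omega\in\mathbb{Z}_Q$ has base-$C$ digits $\omega_0,\dots,\omega_{P-1}$, least significant first. It encodes a \emph{left walk} and a \emph{right walk} up to time $P$. The digit $\omega_0$ encodes the start time, or that it exceeds $P$. From an interior state $i$ at time $t$, the left walk moves up iff $\omega_t<Cp_i$, and the right walk moves up iff $C-1-\omega_t<Cp_i$. For a uniform label, both have the law described above.

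A left label and a right label \emph{meet at time $t$} if their walks are then in opposite interior states $i$ and $-i$. This depends only on their residues modulo $C^t$. We have two facts.
\begin{enumerate}[(F1)]
\item If two labels meet at time $t$ and agree in all digits from position $t$ on, they are not both ruined. Indeed, $p_{-i}=1-p_i$, so their walks remain mirror images.
\item There are at least $2(1-9\eps)\kappa Q$ disjoint pairs of a ruined left label and a ruined right label that meet. To see this, pair left type $(i,t)$ with right type $(-i,t)$ for all $i\ne0$, and use Claim~\ref{clm:walk}.
\end{enumerate}

\paragraph{The graph.}
Let $\delta:=\eps^2$, and let $\ell$ be a large integer. Hidden constants here may depend on $\eps$. There is a family $\cU\subseteq\{0,1\}^d$ of $2^{\Omega(\ell)}$ vectors, each with $\ell$ ones, whose pairwise inner products are at most $\delta\ell/(PQ)$. For example, take $d:=\ell\lceil2PQ/\delta\rceil$, put a single random one in each of $\ell$ equal blocks, and apply Hoeffding's inequality and a union bound.

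Let $X:=\mathbb{Z}_{Q\ell}^d$ and $\chi_u(x):=\lfloor\langle u,x\rangle/\ell\rfloor\in\mathbb{Z}_Q$. For $a\in[Q]$ we have $\chi_u(x+au)=\chi_u(x)+a$. For $u'\in\cU\setminus\{u\}$ we have $\chi_u(x+au')=\chi_u(x)$, unless $\langle u,x\rangle\bmod\ell$ is at least $(1-\delta/P)\ell$. Call such $x$ \emph{marginal for $u$}; they form at most a $\delta/P$ fraction of $X$.

Each side of the graph is a copy of $\mathbb{Z}_Q\times X^P$, of size $N$. Choose $u_1,\dots,u_P\in\cU$ independently and uniformly, and give the vertex $x=(x_0,\dots,x_P)$ the label
\[\omega(x):=x_0+\sum_{t=1}^PC^t\chi_{u_t}(x_t)\in\mathbb{Z}_Q.\]
Every label occurs $N/Q$ times on each side. The residue $\omega(x)\bmod C^t$ does not depend on $u_t,\dots,u_P$.

Player $t\le P$ has a \emph{slot} for each left vertex $x$, each $\pi'\in\{0,\dots,C^t-1\}$, each $u\in\cU$, and each $a\in[Q]$. Let $\pi:=\omega(x)\bmod C^t$. The slot's edge joins $x$ to the right vertex obtained by adding $\pi'-\pi$ to $x_0$ and $au$ to $x_t$. Distinct slots have distinct edges. Each slot has an independent bit that is $1$ with probability $1-\delta$. The player receives the edge iff the bit is $1$ and $\pi,\pi'$ meet at time $t$. The edge is \emph{special} if $u=u_t$.

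Let $T$ be the set of vertices, on both sides, whose label is not ruined. Player $P+1$ receives an edge from each vertex of $T$ to its own new vertex. There are at most $4N$ vertices in all.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\emph{The optimum is large.} A special edge of player $t$ leads to the label $\omega(x)+\pi'-\pi+aC^t$. By the choice of $a$, this can be any label congruent to $\pi'$ modulo $C^t$. So for each pair in (F2), special slots contain a perfect matching between the two label classes. These matchings are disjoint and avoid $T$. Hence
\[\Ex\mu(G)\ge|T|+(1-\delta)\cdot2(1-9\eps)\kappa N\ge2\kappa N(2-10\eps).\]

\emph{The other edges have a small cover.} Consider a non-special edge of player $t$ whose left endpoint has $x_t$ not marginal for $u_t$. It leads to the label $\omega(x)+\pi'-\pi$, so by (F1) it has an endpoint in $T$. Thus all non-special edges are covered by $|T|+\delta N$ vertices.

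\emph{Few special edges are found.} Fix the coins of a protocol with messages of $\Lambda$ bits, and fix $t\le P$. Let $Z_u$ be the bits of player $t$'s slots with vector $u$, and let $\Pi$ be its message. Let $W$ consist of $u_1,\dots,u_P$ and the bits of all other players. The inputs of players $1,\dots,t$, and hence $\Pi$, do not depend on $u_t$. The $Z_u$ are independent, so averaging over $u_t$ gives
\[I(Z_{u_t};\Pi\mid W)\le\Lambda/|\cU|.\]
The output is a function of $(W,\Pi)$ and contains only edges of $G$. So each special edge of player $t$ in the output has a bit that is determined by $(W,\Pi)$. By subadditivity of entropy, the expected number of these edges is at most $\Lambda/(|\cU|H_2(\delta))$, where $H_2$ is the binary entropy.

Given $n$, take the largest $\ell$ with $4N\le n$ and pad with isolated vertices. Since $N=Q(Q\ell)^{dP}$, we have $N\ge n/\mathrm{polylog}(n)$ and $|\cU|=n^{\Omega(1/\log\log n)}$. For small enough $c_k$, the output has $o(N)$ special edges in expectation. Its expected size is then at most $|T|+\delta N+o(N)\le2\kappa N(1+2\eps)$.

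The ratio is therefore at least $(2-10\eps)/(1+2\eps)\ge2-14\eps$. For large $k$ we can take $\eps=O((\log k/k)^{2/3})$ with $P+1\le k$, giving the remaining players no edges. For bounded $k$ the statement is trivial.
\end{proof}

\section{One-Way Communication with Two Players}\label{sec:two}

\begin{theorem}[Formalizing Result~\ref{res:two}]\label{thm:two}
Given a weighted graph $G$, one can compute in deterministic polynomial time a subgraph $H$ with at most $7n$ edges such that $\mu(G\cup G_B)\le\frac32\,\mu(H\cup G_B)$ for every weighted graph $G_B$.
\end{theorem}

The subgraph is the support of the following object.

\begin{definition}
A \emph{flow} $x$ on $G$ gives nonnegative values $x_{uv}$ and $x_{vu}$ to the two arcs of each edge $uv$. Its \emph{support} is the set of edges with a positive arc. Write $\fout(v):=\sum_ux_{vu}$, $\fin(v):=\sum_ux_{uv}$, and $a_v:=\sum_uw_{vu}x_{vu}$. An edge $uv$ is \emph{covered} if $a_u+a_v\ge w_{uv}$. We call $x$ a \emph{cover flow} if:
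\begin{enumerate}[(P1)]
\item every vertex has $\fin(v)\le1/2$ and $\fin(v)+\fout(v)\le9/8$;
\item every edge outside the support is covered.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:exists}
Given rational caps $c_e>0$, one can compute in polynomial time a cover flow in which both arcs of each edge $e$ have value at most $c_e$, and at most $3n$ arcs lie strictly between $0$ and their cap.
\end{lemma}

\begin{lemma}\label{lem:robust}
Let $x$ be a cover flow on $G$ with all values at most $1/8$, and let $H$ be its support. For every $F\subseteq E(G)$ and every weighted graph $G_B$,
\[\mu\big((G\setminus F)\cup G_B\big)\le\frac32\,\mu\big((H\setminus F)\cup G_B\big)+\sum_{uv\in F}w_{uv}(x_{uv}+x_{vu}).\]
\end{lemma}

\begin{mdframed}
\underline{A two-player protocol for maximum weight matching.}
\begin{enumerate}
\item Alice applies Lemma~\ref{lem:exists} to her graph $G$ with all caps $1/8$, and sends the support $H$.
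\item Bob, who holds $G_B$, outputs a maximum weight matching of $H\cup G_B$.
\end{enumerate}
\end{mdframed}

By (P1) the total flow is at most $n/2$, so at most $4n$ arcs have value $1/8$. Thus $H$ has at most $7n$ edges, and Lemma~\ref{lem:robust} with $F=\emptyset$ proves Theorem~\ref{thm:two}. It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:exists}]
We first show that every graph has a flow that satisfies (P1) and covers \emph{all} edges. By the minimax theorem, it suffices to find, for any multipliers $\lambda_e\ge0$, a flow satisfying (P1) with $\sum_{uv}\lambda_{uv}(a_u+a_v)\ge\sum_e\lambda_ew_e$.

Let $\Lambda_v:=\sum_{e\ni v}\lambda_e$. For an edge $e=uv$ with $\lambda_e>0$ and $r:=\Lambda_u/\Lambda_v\ge1$, put
\[\varphi:=\min(1,r/2),\qquad x_{uv}:=\varphi\,\lambda_e/\Lambda_u,\qquad x_{vu}:=(1-\varphi)\,\lambda_e/\Lambda_v.\]
Edges with $\lambda_e=0$ get no flow. In units of $\lambda_e/\Lambda_v$, the edge adds $\varphi/r\le1/2$ to $\fin(v)$ and $1-\varphi\le1/2$ to $\fout(v)$. In units of $\lambda_e/\Lambda_u$, it adds $r(1-\varphi)$ to $\fin(u)$ and $\varphi$ to $\fout(u)$. For $r\ge2$ these are $0$ and $1$. For $r\le2$, the first is $r(2-r)/2\le1/2$ and their sum is $r(3-r)/2\le9/8$. The units at each vertex sum to at most $1$, so (P1) holds. Finally,
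\[\sum_{uv}\lambda_{uv}(a_u+a_v)=\sum_v\Lambda_va_v=\sum_{uv}w_{uv}(\Lambda_ux_{uv}+\Lambda_vx_{vu})=\sum_e\lambda_ew_e.\]
So the flow exists, and linear programming finds one.

Next we impose the caps. Start with $x=0$ and $G_1=G$. In round $i$, find such a flow $x^i$ on $G_i$. Add $t_ix^i$ to $x$, with $t_i$ as large as possible subject to the caps and to $t_1+\dots+t_i\le1$. Stop if this sum reaches $1$. Otherwise obtain $G_{i+1}$ by deleting every edge that has an arc at its cap. There are at most $|E(G)|+1$ rounds. The $t_i$ solve a triangular linear system, so they have polynomial bit length. The final $x$ is a convex combination of the $x^i$. It therefore satisfies (P1) and covers every edge that was never deleted. Each deleted edge has an arc at its cap.

Finally, consider the polytope of flows within the caps that agree with $x$ on the arcs at their cap and have the same $\fin(v)$, $\fout(v)$, and $a_v$ for all $v$. All its points are cover flows. A vertex of it has at most $3n$ arcs strictly between their bounds.
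\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:robust}]
Let $\Mstar$ be a maximum weight matching of $(G\setminus F)\cup G_B$. Let $M_0$ be its edges in $G\setminus H$, let $S$ be their endpoints, and let $M_1:=\Mstar\setminus M_0$. Define $\xi$ by giving value $1$ to each edge of $M_1$ and then, for every arc $(u,v)$ with $u\in S$, adding $x_{uv}$ to the edge $uv$. Then $\xi$ is supported on $H\cup G_B$. By (P2), its weight is $w(M_1)+\sum_{u\in S}a_u\ge w(\Mstar)$. Setting $\xi$ to zero on $F$ loses at most the sum in the statement. So it suffices to check that $\frac23\xi$ satisfies Proposition~\ref{prop:edmonds}(i).

A vertex of $S$ has $\xi$-degree at most $9/8$. Any other vertex has $\xi$-degree at most $1+\fin(v)\le3/2$.

Let $|U|=2b+1$ with $b\ge1$, and let $s:=|U\cap S|$. At most $(2b+1-s)/2$ edges of $M_1$ lie inside $U$. Let $X$ be the flow on arcs from $U\cap S$ to $U$. We need $\xi$ to total at most $3b/2$ inside $U$, so it suffices to show $X\le(b+s-1)/2$.
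\begin{itemize}
\item Suppose $s\ge4$. By (P1), $2X\le\sum_{u\in U\cap S}\fout(u)+\sum_{v\in U}\fin(v)\le\frac{9s}{8}+\frac{2b+1-s}{2}$. So $X\le\frac b2+\frac14+\frac{5s}{16}\le\frac{b+s-1}{2}$.
\item Suppose $s=3$ and $b\ge5$. Then $X\le27/8\le(b+s-1)/2$.
\item In all other cases $(b-2)(s-2)\le2$. There are at most $2bs$ arcs, each of value at most $1/8$. So $X\le bs/4\le(b+s-1)/2$.\qedhere
\end{itemize}
\end{proof}

\section{A Fault-Tolerant Subgraph for Weighted Matching}\label{sec:fault}

The subgraph in this section tolerates deletions and insertions at the same time.

\begin{theorem}[Formalizing Result~\ref{res:fault}]\label{thm:fault}
Given a weighted graph $G$, an integer $f\ge1$, and $\eps\in(0,1]$, one can compute in deterministic polynomial time a subgraph $H$ with at most $7n+21f/\eps$ edges such that
\[\mu\big((G\setminus F)\cup G_B\big)\le(3/2+\eps)\,\mu\big((H\setminus F)\cup G_B\big)\]
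for every set $F$ of at most $f$ edges and every weighted graph $G_B$.
\end{theorem}

For $\tau>0$, let $x^\tau$ be the cover flow of Lemma~\ref{lem:exists} with caps $c_e:=\min(1/8,\tau/w_e)$. Call an edge $e$ \emph{heavy} in $x^\tau$ if one of its arcs has value $\tau/w_e$. Let $w_{\min}$ and $w_{\max}$ be the least and greatest weights in $G$.

\begin{mdframed}
\underline{Computing a fault-tolerant subgraph.}
\begin{enumerate}
\item Set $\tau:=w_{\max}$. While $\tau\ge w_{\min}/(2n)$ and $x^{\tau/2}$ has at most $21f/\eps$ heavy edges, halve $\tau$.
\item Output the support $H$ of $x^\tau$.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:fault}]
The loop runs $O(\log(nw_{\max}))$ times. No edge is heavy for $\tau=w_{\max}$, so the final $x^\tau$ has at most $21f/\eps$ heavy edges. Every other edge of $H$ has an arc of value $1/8$ or an arc strictly between its bounds. As before, there are at most $7n$ such edges.

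If $\tau<w_{\min}/(2n)$ at the end, then every $a_v$ is below $w_{\min}/2$. No edge is covered, so $H=G$ by (P2).

Otherwise $x^{\tau/2}$ has more than $20f/\eps$ heavy edges outside $F$. Give each edge $uv\notin F$ the value $(x^{\tau/2}_{uv}+x^{\tau/2}_{vu})/2$. Each vertex gets total at most $9/16\le2/3$, so each odd set $U$ gets at most $|U|/3\le(|U|-1)/2$. By Proposition~\ref{prop:edmonds},
\[\mu(G\setminus F)\ge\frac{20f}{\eps}\cdot\frac{\tau}{4}.\]
Now apply Lemma~\ref{lem:robust} to $x^\tau$. Its error term is at most $2f\tau\le\frac{2\eps}{5}\,\mu\big((G\setminus F)\cup G_B\big)$. The ratio is therefore at most $\frac{3/2}{1-2\eps/5}\le3/2+\eps$.
\end{proof}

\appendix

\section{Optimality of the Size in Result~\ref{res:fault}}

A perfect matching shows that $\Omega(n)$ edges are needed. For the term $f/\eps$ we take several copies of the instance in Appendix~A.2 of~\cite{AB19}. It uses the following result of~\cite{GKK12}. For every $\delta>0$ and all large even $N$, there is an $N$-vertex bipartite graph whose edges split into $t$ induced matchings of a common size $r\in[(1-\delta)N/4,N/4]$, where $t\to\infty$ as $N\to\infty$.

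\begin{proposition}
For every $\eps\in(0,1/5]$ there are arbitrarily large $n$ and unweighted bipartite $n$-vertex graphs in which, for $f=n$, every $(3/2+\eps)$-approximate $f$-tolerant subgraph has more than $f/(10\eps)$ edges.
\end{proposition}
\begin{proof}
Let $\delta:=\eps/10$ and $q:=\lfloor1/(5\eps)\rfloor+1$. Take $q$ disjoint copies of the graph above and attach a pendant edge to every vertex, so that $f=n=2qN$. Suppose $H$ has at most $f/(10\eps)\le qf/2=q^2N$ edges. For large $N$, each copy has an induced matching with at most $\delta N$ edges in $H$. Choose one in each copy.

Some copy, counted with its pendant edges, contains at most $f/2$ edges of $H$. Delete all of them. In this copy $H$ now has no edges, while $G$ still has a matching of size $r-\delta N\ge N/5$.

In each other copy, delete the pendant edges at the endpoints of the chosen matching. This takes at most $qN/2\le f/2$ further deletions. In such a copy, $G$ has a matching of size $N-r\ge3N/4$. Every remaining edge is either in the chosen matching or meets one of the other $N-2r$ original vertices. So $H$ has no matching larger than $N-2r+\delta N\le(1+3\delta)N/2$ there.

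The ratio after the deletions is at least
\[\frac{\frac34(q-1)+\frac15}{\frac12(1+3\delta)(q-1)}\ge\frac{3/2+2\eps}{1+3\eps/10}>\frac32+\eps.\qedhere\]
\end{proof}

\end{document}
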